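\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ques}{Question}

\newcommand{\Hth}{\mathbb{H}^3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nr}{\operatorname{n}}

\begin{document}

\title{Arithmetic knot complements with large systole}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct one-cusped arithmetic hyperbolic 3-manifolds in which all closed
geodesics and all cusp slopes are arbitrarily long. They cover the Picard
orbifold, and they come from reducing a curve of deformations of the Picard
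group modulo large primes.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A knot in a closed orientable 3-manifold is called \emph{arithmetic} if its
complement is an arithmetic hyperbolic manifold. A series of results shows that
having a single cusp is a strong restriction on an arithmetic manifold. The
figure eight knot is the only arithmetic knot in $S^3$ \cite{Reid}, and many
lens spaces contain none at all \cite{BR1}. Arithmetic knot complements fall
into finitely many commensurability classes \cite{CLR}, their homology is
constrained \cite{BR2}, and the Bianchi groups have only finitely many maximal
one-cusped congruence subgroups \cite{Pe}.

This paper concerns the corresponding question for local geometry. The
\emph{systole} of a hyperbolic 3-manifold is the length of its shortest closed
geodesic. The \emph{waist size} of a one-cusped manifold is the length of the
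shortest essential loop on its maximal cusp torus \cite{Ad}. For knots in
non-hyperbolic closed manifolds, both quantities are universally bounded (see
\cite{AR}, \cite{Ag}, \cite{La}).

If we allow many cusps, principal congruence covers give arithmetic manifolds of
arbitrarily large systole (see \cite{LL}). On the other hand, the usual way to
keep a single cusp is to take cyclic covers of a fixed manifold. Every such cover
contains the commutator subgroup, so their systoles are bounded. These
observations suggest the following question, which does not seem to be answered
in the literature.

\begin{ques}
Is there an upper bound for the systole of an arithmetic knot complement?
\end{ques}

We show that there is not, even among the covers of one Bianchi orbifold. Let
$\Delta=PSL(2,\Z[i])$ be the Picard group.

\begin{thm}\label{mainthm}
For every $R>0$, there is a one-cusped hyperbolic 3-manifold which finitely
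covers $\Hth/\Delta$ and whose systole and waist size both exceed $R$.
\end{thm}

This follows from a strong form of residual finiteness for $\Delta$ in which
only one-cusped subgroups are used.

\begin{thm}\label{groupthm}
Let $S$ be a finite set of non-trivial elements of $\Delta$. There is an integer
$m\geq 1$ such that, for every sufficiently large prime $q\equiv -1 \pmod m$,
the group $\Delta$ has a subgroup $\Gamma$ of index $q+1$ with the following
properties:
\begin{enumerate}
\item $\Hth/\Gamma$ has exactly one cusp, and
\item $\Gamma$ contains no $\Delta$-conjugate of an element of $S$.
\end{enumerate}
\end{thm}

The group $\Gamma$ is a point stabilizer for an action of $\Delta$ on the
projective line $\PP^1(\F_q)$. Quotients of type $PSL(2,\F_q)$ are a standard
source of covers (see \cite{LR}), and Garoufalidis and Reid \cite{GR} used the
exceptional permutation actions of small groups of this type to build one-cusped
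covers. Reducing the discrete representation modulo a prime cannot work here,
because the cusp group then fixes a point of the projective line. We therefore
first deform the representation, as in Thurston's theory of hyperbolic Dehn
surgery \cite{Th}. The real points of our deformation are unitary, and this
positivity lets us choose a reduction in which no element of $S$ has a fixed
point. A character sum argument, modeled on Davenport's treatment of primitive
roots \cite{Da}, makes the cusp group transitive at the same time.

In \S\ref{prelim}, we collect the facts we need about the Picard group,
quaternion algebras and character sums. The deformation is constructed in
\S\ref{curve}, and both theorems are proved in \S\ref{mainproof}. In
\S\ref{remarks}, we identify the monodromy of the covers and explain why they do
not decide the conjecture of Baker and Reid on arithmetic knots in homology
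spheres.

\section{Preliminaries}\label{prelim}

\subsection{}\label{picard}
The group $\Delta$ is generated by the M\"obius transformations
$$t(z)=z+1,\qquad u(z)=z+i,\qquad l(z)=-z,\qquad a(z)=-1/z,$$
and a complete set of relations is
\begin{equation}\label{relations}
[t,u]=l^2=(tl)^2=(ul)^2=a^2=(al)^2=(ta)^3=(ual)^3=1
\end{equation}
(see \cite{Sw}, \cite{Fi}). The orbifold $\Hth/\Delta$ has one cusp, and the
stabilizer of $\infty$ is
$$P=\langle t,u,l\rangle=\{z\mapsto \pm z+c \mid c\in\Z[i]\}.$$

\begin{lem}\label{action}
Suppose that $\Delta$ acts on a finite set $\Omega$ and that $P$ is transitive.
Let $\Gamma$ be the stabilizer of a point. Then $\Gamma$ has index $|\Omega|$
and $\Hth/\Gamma$ has one cusp. Moreover, $\Gamma$ contains a conjugate of
$\gamma\in\Delta$ if and only if $\gamma$ fixes a point of $\Omega$.
\end{lem}

\begin{proof}
We may identify $\Omega$ with $\Delta/\Gamma$. The cusps of $\Hth/\Gamma$
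correspond to the double cosets $P\backslash\Delta/\Gamma$, that is, to the
orbits of $P$ on $\Omega$. The conjugates of $\Gamma$ are the stabilizers of the
points of $\Omega$.
\end{proof}

\subsection{}\label{quaternions}
Let $F$ be a field of characteristic other than $2$ and let $b\in F^*$. Write
$H(F,b)$ for the quaternion algebra over $F$ with basis $1,\qi,\qj,\qk$, where
$$\qi^2=-1,\qquad \qj^2=-b,\qquad \qk=\qi\qj=-\qj\qi.$$
For $g=g_0+g_1\qi+g_2\qj+g_3\qk$, put
$$f(g)=g_1^2+b(g_2^2+g_3^2),\qquad \tr(g)=2g_0,\qquad \nr(g)=g_0^2+f(g).$$
Then $(g-g_0)^2=-f(g)$, or equivalently $g^2=\tr(g)g-\nr(g)$. It follows that
$g^2$ is a scalar if $\tr(g)=0$, and that $g^3$ is a scalar if
$\tr(g)^2=\nr(g)$. The norm $\nr$ is multiplicative. If $\nr(g)\ne0$, then $g$
is invertible, with inverse a scalar multiple of $\bar g=\tr(g)-g$.

When $F$ is finite or $F=\C$, the algebra $H(F,b)$ is isomorphic to $M_2(F)$,
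and the norm corresponds to the determinant. We fix such an isomorphism and
identify $H(F,b)^*/F^*$ with $PGL(2,F)$.

\begin{lem}\label{nofixed}
Let $q\equiv3\pmod 4$ be prime and let $g\in H(\F_q,b)^*$. If $f(g)$ is a
non-zero square, then $g$ has no fixed point on $\PP^1(\F_q)$.
\end{lem}

\begin{proof}
A fixed point gives an eigenvalue $\lambda\in\F_q$, and then
$(\lambda-g_0)^2=-f(g)$. This is impossible because $-1$ is not a square in
$\F_q$.
\end{proof}

\subsection{}\label{sums}
We use Weil's estimate in the following form. It is the bound for the sum of a
non-trivial Dirichlet character of the polynomial ring over $\F_q$, taken over
the monic linear polynomials (see \cite[\S2]{Wa}). Multiplicative characters are
extended by zero.

\begin{thm}[Weil]\label{weil}
Let $\xi_1,\dots,\xi_k$ be algebraic over $\F_q$ and pairwise non-conjugate, and
let $d$ be the sum of their degrees. Let $\chi_j$ be a character of
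$\F_q(\xi_j)^*$. If some $\chi_j$ is non-trivial, then
$$\Big|\sum_{s\in\F_q}\prod_{j=1}^k\chi_j(s-\xi_j)\Big|\leq(d-1)\sqrt q.$$
\end{thm}

For odd $q$, let $\eta$ denote the quadratic character of $\F_q$. If $p$ is a
monic irreducible polynomial over $\F_q$ with root $\xi$, then $p(s)$ is the
norm of $s-\xi$. Since the norm map is onto, $\eta(p(s))$ is the value at
$s-\xi$ of a character of $\F_q(\xi)^*$ of order exactly two. Thus Theorem
\ref{weil} applies to sums involving $\eta$ of a polynomial.

\section{A Curve of Representations of $\Delta$}\label{curve}

Define polynomials in $\Z[s]$ by
$$X=s^2+2s-1,\qquad Y=-s^2+2s+1,\qquad E=s^2+1,$$
$$N=X^2+E^2,\qquad M=Y^2+E^2.$$
Since $X^2+Y^2=2E^2$, we have
\begin{equation}\label{conic}
N+M=4E^2.
\end{equation}
Let $F$ be a field of characteristic other than $2$. We say that $s\in F$ is
\emph{admissible} if $E$, $N$ and $M$ are all non-zero at $s$. For admissible
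$s$, consider the following elements of $H(F,NM)$:
$$T=X+E\qi,\qquad U=Y+E\qi,\qquad L=\qj,\qquad A=N\qi+\qk.$$
By \eqref{conic}, their norms are
\begin{equation}\label{norms}
\nr(T)=N,\qquad \nr(U)=M,\qquad \nr(L)=NM,\qquad \nr(A)=4E^2N.
\end{equation}
In particular, all four are invertible.

\begin{lem}\label{hom}
For admissible $s$, sending $t,u,l,a$ to $T,U,L,A$ defines a homomorphism
$\rho_s:\Delta\to H(F,NM)^*/F^*$.
\end{lem}

\begin{proof}
We check the relations \eqref{relations}. The elements $T$ and $U$ commute. Each
of
$$L,\qquad TL=X\qj+E\qk,\qquad UL=Y\qj+E\qk,\qquad A,\qquad AL=N(\qk-M\qi)$$
has trace zero, so its square is a scalar. Next, $\tr(TA)=-2EN$ and
$\nr(TA)=4E^2N^2$, so $(TA)^3$ is a scalar. Finally, $\tr(UAL)=2ENM$ and
$\nr(UAL)=4E^2N^2M^2$, so $(UAL)^3$ is a scalar.
\end{proof}

The complex parameter $s=i$ is not admissible. It corresponds to the complete
hyperbolic structure, in the following sense.

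\begin{lem}\label{limit}
For $s\in\C$ near $i$ with $s\ne i$, the isomorphisms
$H(\C,NM)\cong M_2(\C)$ can be chosen so that, as $s\to i$, the representations
$\rho_s$ converge to a conjugate of the inclusion $\Delta\subset PGL(2,\C)$.
\end{lem}

\begin{proof}
At $s=i$ we have $E=0$, $X=-2+2i$, $Y=2+2i$ and $N=-M=X^2\ne0$. So nearby values
$s\neq i$ are admissible, and there is a continuous function $w$ near $i$ with
$w^2=-NM$ and $w(i)=N(i)$. Use the isomorphism
$$\qi\mapsto\begin{pmatrix}0&1/E\\-E&0\end{pmatrix},\qquad
\qj\mapsto\begin{pmatrix}w&0\\0&-w\end{pmatrix}.$$
It sends $T$, $U$ and $A$ to
$$\begin{pmatrix}X&1\\-E^2&X\end{pmatrix},\qquad
\begin{pmatrix}Y&1\\-E^2&Y\end{pmatrix},\qquad
\begin{pmatrix}0&(N-w)/E\\-E(N+w)&0\end{pmatrix}.$$
By \eqref{conic}, $(N-w)(N+w)=4E^2N$. Hence $A$ acts by
$$z\mapsto-\frac{4N}{(N+w)^2z}.$$
As $s\to i$, the transformations given by $T,U,L,A$ therefore converge to
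$$z\mapsto z+\frac1X,\qquad z\mapsto z+\frac1Y,\qquad z\mapsto-z,\qquad
z\mapsto-\frac1{X^2z},$$
with $X$ and $Y$ evaluated at $i$. Since $X(i)/Y(i)=i$, these become $t,u,l,a$
in the coordinate $X(i)z$.
\end{proof}

For each $\gamma\in\Delta$, fix a word in $t,u,l,a$ and their inverses that
represents $\gamma$. Replace the generators by $T,U,L,A$ and their inverses by
$\bar T,\bar U,\bar L,\bar A$, and multiply out. The result is an expression
$$g_\gamma=g_0+g_1\qi+g_2\qj+g_3\qk,\qquad g_0,g_1,g_2,g_3\in\Z[s],$$
whose value at any admissible $s$, in any of our fields, represents
$\rho_s(\gamma)$. Put
$$f_\gamma=g_1^2+NM(g_2^2+g_3^2)\in\Z[s].$$

\begin{lem}\label{positive}
If $\gamma\ne1$, then $f_\gamma$ is non-zero and has positive leading
coefficient.
\end{lem}

\begin{proof}
If $g_1=g_2=g_3=0$, then $\rho_s(\gamma)=1$ for all admissible $s\in\C$, and
Lemma \ref{limit} gives $\gamma=1$. So one of these three polynomials is
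non-zero. Since $NM$ is positive on $\R$, the polynomial $f_\gamma$ is positive
at all but finitely many real numbers.
\end{proof}

We now turn to the cusp group. Let $q\equiv3\pmod4$ be prime, so that
$\F_{q^2}=\F_q(i)$. We identify this field with the subalgebra of $H(\F_q,NM)$
spanned by $1$ and $\qi$. The group
$$C=\F_{q^2}^*/\F_q^*$$
is cyclic of order $q+1$. Write $C^e$ for its subgroup of $e$-th powers. The
unique character of $C$ of order two is $z\mapsto\eta(\nr(z))$, so $C^2$
consists of the classes whose norm is a square.

\begin{lem}\label{transitive}
Let $s\in\F_q$ be admissible. Suppose that $N(s)$ and $M(s)$ are squares and
that $X(s)+iE(s)$ generates $C^2$. Then $\rho_s(P)$ is a dihedral group of order
$q+1$, and it acts simply transitively on $\PP^1(\F_q)$.
\end{lem}

\begin{proof}
The class of $T$ generates $C^2$, and the class of $U$ lies in $C^2$ by
\eqref{norms}. We have $\qj z\qj^{-1}=\bar z$ for $z\in\F_{q^2}$, so the
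involution $\rho_s(l)$, which is not in $C$, inverts $C$. Hence $\rho_s(P)$ is
the dihedral group $C^2\cup C^2\qj$, of order $q+1$.

A non-trivial element of $C^2$ is represented by $z=z_0+z_1\qi$ with $z_1\ne0$,
and $f(z)=z_1^2$. An element of $C^2\qj$ is represented by $z\qj$ with $\nr(z)$
a non-zero square, and $f(z\qj)=\nr(z)NM$. In both cases Lemma \ref{nofixed}
shows that there is no fixed point. A group of order $q+1$ acting freely on
$q+1$ points is simply transitive.
\end{proof}

\section{Proof of the Main Theorem}\label{mainproof}

It remains to find one parameter at which Lemmas \ref{nofixed} and
\ref{transitive} both apply.

\begin{prop}\label{parameter}
Let $f_1,\dots,f_r\in\Z[s]$ be non-zero polynomials with positive leading
coefficients $c_1,\dots,c_r$, and suppose that $f_1=N$. Put $m=8c_1\cdots c_r$.
For every sufficiently large prime $q\equiv-1\pmod m$, there is an $s\in\F_q$
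such that
\begin{enumerate}
\item each $f_j(s)$ is a non-zero square, and
\item $X(s)+iE(s)$ generates $C^2$.
\end{enumerate}
\end{prop}

\begin{proof}
The implied constants below depend only on $f_1,\dots,f_r$.

First, each $c_j$ is a non-zero square modulo $q$. Indeed, $2$ is a square
because $q\equiv7\pmod8$. If $\ell$ is an odd prime dividing $m$, then quadratic
reciprocity gives
$\left(\frac{\ell}{q}\right)=\left(\frac{-q}{\ell}\right)=1$.

Let $G$ be the set of $s\in\F_q$ at which no $f_j$ vanishes, so that
$|G|=q-O(1)$. For $J\subset\{1,\dots,r\}$, write $f_J=\prod_{j\in J}f_j$. For
$s\in G$, put
$$W(s)=\prod_{j=1}^r\big(1+\eta(f_j(s))\big)=\sum_J\eta(f_J(s)).$$
Thus $W(s)=2^r$ if $s$ satisfies (1), and $W(s)=0$ otherwise.

Let
$$h=X+iE=(1+i)s^2+2s+(i-1).$$
Its discriminant is $12$, so for $q>3$ it has two distinct roots
$\xi_1,\xi_2\in\F_{q^2}$. The polynomials $X$ and $E$ have no common root, since
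$X-E=2(s-1)$ and $E(1)=2$. So $h$ has no root in common with its Galois
conjugate $X-iE$. Consequently, neither $\xi_1$ nor $\xi_2$ lies in $\F_q$, and
they are not conjugate over $\F_q$. In particular, $h(s)$ defines an element of
$C$ for every $s\in\F_q$. For a character $\chi$ of $C$, put
$$\Sigma(\chi)=\sum_{s\in G}W(s)\chi(h(s)).$$
We estimate these sums in two cases.

\smallskip
\emph{Case 1: $\chi^2=1$.} If $\chi$ has order two, then
$\chi(h(s))=\eta(N(s))$, which equals $1$ whenever $W(s)\ne0$. So
$\Sigma(\chi)=\Sigma(1)$.

To estimate $\Sigma(1)$, write $f_J=c_Jv_J^2k_J$, where
$c_J=\prod_{j\in J}c_j$, the polynomials $v_J,k_J\in\Q[s]$ are monic, and $k_J$
is squarefree. For large $q$, all of these factorizations can be reduced modulo
$q$, and each $k_J$ remains squarefree. Since $\eta(c_J)=1$, we have
$\eta(f_J(s))=\eta(k_J(s))$ for $s\in G$. If $k_J=1$, the subset $J$ contributes
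$|G|$ to $\Sigma(1)$. Otherwise it contributes $O(\sqrt q)$, by Theorem
\ref{weil}. The empty set is of the first kind, so
\begin{equation}\label{mainterm}
\Sigma(1)\geq q-O(\sqrt q).
\end{equation}

\smallskip
\emph{Case 2: $\chi^2\ne1$.} Regard $\chi$ as a character of $\F_{q^2}^*$, so
that
$$\chi(h(s))=\chi(1+i)\,\chi(s-\xi_1)\,\chi(s-\xi_2).$$
Factor $f_J$ into irreducibles over $\F_q$ and choose a root of each factor,
taking $\xi_1$ or $\xi_2$ when possible. By \S\ref{sums}, the function
$\eta(f_J(s))\chi(h(s))$ is a constant of modulus one times a product of the
kind in Theorem \ref{weil}, with $d\leq\deg f_J+4$. The character attached to
$\xi_1$ is $\chi$ times a character of order at most two, and so it is
non-trivial. Summing over $J$, we obtain
\begin{equation}\label{errorterm}
\Sigma(\chi)=O(\sqrt q),
\end{equation}
uniformly in $\chi$.

\smallskip
Now let $n=(q+1)/2$. An element of $C$ generates $C^2$ exactly when it lies in
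$C^2$ but not in $C^{2\ell}$ for any prime $\ell$ dividing $n$. By
inclusion--exclusion and orthogonality of characters, the indicator function of
the set of generators of $C^2$ is
$$\sum_{e\mid n}\frac{\mu(e)}{2e}\sum_{\chi^{2e}=1}\chi,$$
where $\mu$ is the M\"obius function. The inner sum has $2e$ terms, exactly two
of which fall under Case 1. Let $G'$ be the set of $s\in G$ satisfying (2). Then
\eqref{errorterm} gives
$$\sum_{s\in G'}W(s)
=\sum_{e\mid n}\frac{\mu(e)}{2e}\sum_{\chi^{2e}=1}\Sigma(\chi)
=\frac{\varphi(n)}{n}\,\Sigma(1)+O\big(2^{\omega(n)}\sqrt q\big),$$
where $\varphi$ is Euler's function and $\omega(n)$ is the number of distinct
primes dividing $n$. We have $n/\varphi(n)\leq2^{\omega(n)}=q^{o(1)}$. By
\eqref{mainterm}, the right side is therefore positive for large $q$. So $W$ is
non-zero at some point of $G'$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groupthm}]
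Apply Proposition \ref{parameter} to the polynomials $N$, $M$, $E^2$ and
$f_\gamma$ for $\gamma\in S$. Their leading coefficients are positive, by
inspection and by Lemma \ref{positive}. Let $m$, $q$ and $s$ be as in the
proposition. Then $q\equiv3\pmod4$ and $s$ is admissible, so Lemma \ref{hom}
gives an action $\rho_s$ of $\Delta$ on $\PP^1(\F_q)$.

By Lemma \ref{transitive}, the subgroup $P$ is transitive. For $\gamma\in S$,
the value $f_\gamma(s)$ is a non-zero square, so $\gamma$ has no fixed point by
Lemma \ref{nofixed}. Lemma \ref{action} now shows that a point stabilizer
$\Gamma$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Since $\Delta$ is a lattice, it has finitely many conjugacy classes of elliptic
elements, and finitely many conjugacy classes of loxodromic elements of
translation length at most $R$. Let $S$ consist of a representative of each of
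these classes, together with the translations $z\mapsto z+c$ for $c\in\Z[i]$
with $0<|c|\leq R$. By Dirichlet's theorem there are arbitrarily large primes
$q\equiv-1\pmod m$, so Theorem \ref{groupthm} provides a subgroup $\Gamma$.

This group is torsion-free, so $\Hth/\Gamma$ is a one-cusped manifold. It
contains no loxodromic element of translation length at most $R$, so the systole
exceeds $R$.

An element of $\Delta-P$ has lower left entry of modulus at least $1$, so it
moves the open horoball above height $1$ off itself. This horoball therefore
projects to an embedded cusp of $\Hth/\Gamma$. On the horosphere at height $1$,
the translation $z\mapsto z+c$ has length $|c|$. Every non-trivial element of
$\Gamma\cap P$ is such a translation with $|c|>R$. Lengths on the maximal cusp
are no smaller, so the waist size exceeds $R$.
\end{proof}

\section{Remarks}\label{remarks}

The monodromy of these covers is easy to determine, and it gives some
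information about the closed manifolds in which our knots lie. We first record a
fact about all one-cusped manifold covers of the Picard orbifold.

\begin{lem}\label{kernel}
Let $\Gamma\subset\Delta$ be torsion-free, of finite index, and with one cusp.
Then the image of $\Gamma$ in the group of permutations of $\Delta/\Gamma$ is a
quotient of the fundamental group of every Dehn filling of $\Hth/\Gamma$.
\end{lem}

\begin{proof}
The peripheral subgroup $\Gamma\cap P$ consists of translations. Conjugation by
an element of $P$ either fixes or inverts each translation, so $\Gamma\cap P$ is
normal in $P$. It fixes a point of $\Delta/\Gamma$, and $P$ is transitive, so it
acts trivially.
\end{proof}

\begin{prop}\label{monodromy}
Let $\rho_s$ and $\Gamma$ be as in the proof of Theorem \ref{mainthm}, with
$q>7$. Then $\rho_s(\Delta)=PSL(2,\F_q)$, and $\Gamma$ is a maximal subgroup of
$\Delta$. The first homology group of every Dehn filling of $\Hth/\Gamma$ has a
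cyclic quotient of order $(q-1)/2$.
\end{prop}

\begin{proof}
The norms \eqref{norms} are squares, so the image lies in $PSL(2,\F_q)$. Since
$q\equiv7\pmod8$, we have $q\geq23$. For such $q$, Dickson's classification
\cite{Di} shows that a dihedral subgroup of order $q+1$ is maximal in
$PSL(2,\F_q)$. The element $A=N\qi+\qk$ is not of the form $z$ or $z\qj$ with
$z\in\F_{q^2}$, so $\rho_s(a)\notin\rho_s(P)$. Hence $\rho_s$ is onto
$PSL(2,\F_q)$.

This group is doubly transitive on $\PP^1(\F_q)$, so $\Gamma$ is maximal. The
image of $\Gamma$ is a Borel subgroup, which maps onto $\F_q^*/\{\pm1\}$. The
last statement now follows from Lemma \ref{kernel}.
\end{proof}

Together with Petersen's theorem \cite{Pe}, Proposition \ref{monodromy} shows
that all but finitely many of our groups are non-congruence subgroups.

Baker and Reid conjecture that the only integral homology spheres containing an
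arithmetic knot are the $1/n$ surgeries on the figure eight knot (see
\cite{BR2}). We do not settle this conjecture: by Proposition \ref{monodromy},
the knots constructed here do not lie in homology spheres. Lemma \ref{kernel}
shows that a counterexample covering $\Hth/\Delta$ would have to come from a
permutation action with perfect point stabilizers.

Finally, the systoles of principal congruence covers grow logarithmically with
their volumes (see \cite{LL}). Our argument does not give this rate, and we do
not know whether one-cusped arithmetic manifolds can attain it.

\end{document}
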